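# Strong Eigenstate Thermalization in the Double-Scaled SYK Model: A Proof by Positive Commutators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the strong eigenstate thermalization hypothesis (ETH) for few-body operators in the double-scaled SYK model, at every value of the double-scaling parameter. With probability at least $1-\exp(-N^r)$ for any fixed $r$, every eigenstate in the bulk of the spectrum has diagonal and off-diagonal matrix elements at most $N^{-1/8+o(1)}$, for all products of a fixed number of Majorana modes. Every initial state supported in the bulk thermalizes within time $N^{1/2+\epsilon}$, and the exponent $1/2$ is optimal. We assume no clustering, mixing, non-degeneracy or non-resonance. The main step is to show that the finite-$N$ chord operators have a positive commutator, up to an error smaller than the relaxation rate. The precision obtained is a power of the entropy, not an exponential.

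## 1 Introduction

The ETH explains the thermalization of an isolated system by a property of single energy eigenstates [1, 2]. Its weak form allows a small fraction of non-thermal eigenstates. Its strong form allows none, and this is what thermalization from every initial state requires.

Numerical work suggests that in chaotic systems the non-thermal fraction is doubly exponentially small in the entropy, and hence eventually zero [3]. Kawamoto [4] proposed to derive this for holographic theories from two conditions. One is exponential smallness of the long-time averaged thermal two-point function. The other is Gaussian clustering of long-time averaged correlators up to exponentially high order. Non-degeneracy and non-resonance of the spectrum are also assumed. His interacting example relies on two conjectured inequalities, and it leaves out back reaction and wormholes. An unconditional proof for a microscopic holographic Hamiltonian was left open.

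Forms of the strong ETH have been proved for Wigner matrices [5], for a free fermion chain [6] and for special Clifford circuits [7]. For the SYK model the evidence is numerical [8, 9]. Recent rigorous work determines its free energy and spectral edge [10, 11], a mesoscopic local law [12], delocalization of its eigenvectors [13] and a volume law for their entanglement [14]. The last two results use rotation invariance. That symmetry cannot by itself give the statement proved here, which is false for the equally invariant quadratic model.

In this paper we prove the strong ETH for the double-scaled SYK model, whose chord Hilbert space is interpreted as a bulk Hilbert space of two-dimensional gravity [15, 16]. To our knowledge this is the first proof of the strong ETH for operators of fixed size in an interacting SYK model.

The large $N$ solution of the model does not settle the question. An operator of fixed size anticommutes with only a fraction of order $N^{-1/2}$ of the terms of the Hamiltonian, so it is conserved in the limit. Its relaxation rate is of the same order as the first finite-$N$ correction to the chord algebra. That correction must therefore be controlled, in operator norm.

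We use the Fock space of the Gaussian couplings and the spectrum of the sign matrix, as introduced for this model by Basu, Kothari and Midha [10] and developed in [11, 17]. A sampling device in Appendix A is taken from He [11]. The use of a positive commutator goes back to Putnam and Kato [18], and the limiting algebra is the $q$-oscillator of [19]. The new ingredients are an occupation bound for the corrections to that algebra, a proof that the leading correction is asymptotically a scalar, and an operator Langevin equation that turns these facts into thermalization.

Section 2 fixes the notation and states the result. Section 3 gives two sufficient conditions for the strong ETH, and Section 4 verifies them. Section 5 compares the result with the standard ansatz and shows that the time scale is optimal. Section 6 lists what remains open. Appendix A proves the inequalities for the sign matrix.

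## 2 Short Review of the Strong ETH and Main Result

### 2.1 The model

Let $N$ and $p$ be even, with $\lambda=2p^2/N$ in a fixed compact subset of $(0,\infty)$. Let $\chi_1,\dots,\chi_N$ be Majorana operators on $\mathbb C^{2^{N/2}}$, with $\{\chi_i,\chi_j\}=2\delta_{ij}$. Write $\mathcal I$ for the set of $p$-element subsets of $\{1,\dots,N\}$, and $M=|\mathcal I|$. The Hamiltonian is

$$
H=\frac1{\sqrt M}\sum_{I\in\mathcal I}g_I\Gamma_I,\qquad \Gamma_I=i^{p(p-1)/2}\chi_{i_1}\cdots\chi_{i_p},
$$

where the $g_I$ are independent standard Gaussians. We have $\Gamma_I\Gamma_J=\sigma_{IJ}\Gamma_J\Gamma_I$ with $\sigma_{IJ}=(-1)^{|I\cap J|}$. Set

$$
\delta=\frac pN\asymp N^{-1/2},\qquad q=\frac1M\sum_J\sigma_{IJ}=e^{-\lambda}+o(1),\qquad \rho=\frac1{\sqrt{1-q}}.
$$

The spectral edges are $\pm E_0+o(1)$, where $E_0=2\rho$ [11]. For $|E|<E_0$ put $v(E)=\sqrt{E_0^2-E^2}$.

For $e\in\mathbb R^N$ let $\chi(e)=\sum_i e_i\chi_i$. Our class of observables is

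$$
\mathcal A_k=\big\{\,i^{k(k-1)/2}\chi(e_1)\cdots\chi(e_k)\ :\ e_1,\dots,e_k\text{ orthonormal}\,\big\}.
$$

Let $\mathcal H_{E,\Delta E}$ be the span of the eigenstates with $|E_n-E|\le\Delta E$. Following [4], let $\Delta^\epsilon_{\rm diag}[O]$ be the fraction of eigenstates in this shell whose expectation value differs from the microcanonical one by more than $\epsilon$. Let $\Delta^\epsilon_{\rm off}[O]$ be the fraction of off-diagonal elements in the shell that exceed $\epsilon$ in modulus. The weak ETH says that these fractions tend to zero. The strong ETH says that they vanish, for some $\epsilon\to0$.

### 2.2 Main result

Write $O(t)=e^{iHt}Oe^{-iHt}$ and

$$
\Delta_T=N^{-1/8}+N^{1/4}T^{-1/2}.
$$

**Theorem 1.** *Fix $k\ge1$ and $\alpha,r>0$. For large $N$, the following holds with probability at least $1-\exp(-N^r)$. For all $O\in\mathcal A_k$, all $T>0$, all $|E|<E_0$, all unit vectors $\psi\in\mathcal H_{E,\Delta_T}$ and all unit vectors $\phi$,*

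$$
\frac1T\int_0^T\big|\langle\phi|O(t)|\psi\rangle\big|\,dt\ \le\ \frac{N^\alpha\Delta_T}{v(E)^2}. \tag{2.1}
$$

The observable and both states may depend on the couplings.

**Corollary 2.** *On the same event, the following hold for all $O\in\mathcal A_k$.*

1. *(Strong ETH.) In any eigenbasis, for every $n$ with $|E_n|<E_0$ and every $m$,*
$$
|\langle E_m|O|E_n\rangle|\le N^{-1/8+\alpha}\,v(E_n)^{-2}.
$$
*In every shell on which $v\ge v_0$ we therefore have $\Delta^\epsilon_{\rm diag}[O]=\Delta^\epsilon_{\rm off}[O]=0$ for $\epsilon=2N^{-1/8+\alpha}v_0^{-2}$.*

2. *(Thermalization and equilibration.) Every unit vector $\psi$ supported on energies with $v\ge v_0$ satisfies*
$$
\frac1T\int_0^T|\langle\psi|O(t)|\psi\rangle|\,dt\lesssim N^\alpha\Delta_T^{1/2}v_0^{-2}.
$$

*Proof.* For eigenstates the integrand in (2.1) is constant, so part 1 follows by letting $T\to\infty$. The microcanonical value is an average of diagonal elements and obeys the same bound. For part 2 we may assume $\Delta_T\le1$. Split the ket into $O(1/\Delta_T)$ shells, apply (2.1) to each, and use the Cauchy–Schwarz inequality. ∎

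## 3 Sufficient Conditions for the Strong ETH

In this section the $\Gamma_I$ may be any Hermitian unitaries of dimension $2^{N/2}$. We take parameters $\delta\asymp N^{-1/2}$ and $q$ in a compact subset of $(0,1)$, and define $\rho$, $E_0$, $v$ as above. The observable $O$ is a fixed Hermitian unitary. It anticommutes with a fraction $\kappa\asymp\delta$ of the $\Gamma_I$ and commutes with the rest.

### 3.1 The Fock space of the couplings

Let $\mathcal F$ be the space of $\mathbb C^{2^{N/2}}$-valued functions of $g$ that are square integrable for the Gaussian measure. Let $\mathcal F_L$ be the subspace of polynomials of degree at most $L$. With $a_I=\partial/\partial g_I$ we have $g_I=a_I+a_I^\dagger$. Define

$$
b_I=a_I\Gamma_I,\qquad b=\frac1{\sqrt M}\sum_Ib_I,\qquad \hat n=\sum_Ib_I^\dagger b_I .
$$

Then $H=b+b^\dagger$ and $\hat n\le L$ on $\mathcal F_L$. The operators $b$ and $b^\dagger$ close and open a chord, and they are defined at finite $N$. Let $b_-$ be the part of $b$ that anticommutes with $O$. We also need

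$$
A=i(b-b^\dagger),\qquad C=[b,b^\dagger],\qquad D=\rho^2-b^\dagger b,\qquad \tilde b=b_--\kappa b .
$$

Direct computation gives $i[H,\hat n]=A$ and $i[H,A]=2C$. Thus $A$ is the velocity of the chord number and $2C$ is its acceleration.

**Notation.** Operator norms and operator inequalities on $\mathcal F$ always refer to restrictions to $\mathcal F_L$, with $L=N^a$. We write $X\prec Y$ if, for all fixed $a,\alpha>0$, we have $X\le N^\alpha Y$ for large $N$, uniformly in all vectors and parameters. The symbol $O_\prec(Y)$ denotes a number, vector or operator of norm $\prec Y$. Since $a$ is arbitrary, these estimates remain available after polynomially many creation operators have been applied. The symbol $\lesssim$ hides only constants.

Bounds on $\mathcal F_L$ pass to individual Hamiltonians by the moment method.

**Lemma 3.** *Let $F(g)$ be a matrix whose entries are polynomials of degree at most $n$. Suppose that $|\langle\xi',F\xi\rangle|\le\epsilon$ for all unit $\xi,\xi'\in\mathcal F_{2mn}$. Then $\mathbb P(\|F(g)\|>2\epsilon)\le2^{N/2}4^{-m}$.*

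*Proof.* The quantity $\mathbb E\operatorname{Tr}(F^\dagger F)^m$ is a sum of $2^{N/2}$ expectation values of $(F^\dagger F)^m$ in constant unit vectors. All intermediate vectors lie in $\mathcal F_{2mn}$, so each term is at most $\epsilon^{2m}$. Apply Markov's inequality. ∎

### 3.2 Two conditions

**Condition 1 (Positive commutator).**

$$
bb^\dagger=1+q\,b^\dagger b+O_\prec(\delta), \tag{3.1}
$$

$$
C\ge-O_\prec(\delta^{3/2}). \tag{3.2}
$$

**Condition 2 (Weak noise).** For unit $\xi\in\mathcal F_L$,

$$
\|\tilde b\,\xi\|\prec\delta^{1/2}\big(\|D\xi\|+\delta\big). \tag{3.3}
$$

The norm of $b^\dagger b$ on $\mathcal F_L$ equals that of $bb^\dagger$ on $\mathcal F_{L-1}$. Hence (3.1) alone implies $\|b\|\le\rho+O_\prec(\delta)$. It also implies

$$
bb^\dagger=\rho^2-qD+O_\prec(\delta),\qquad C=(1-q)D+O_\prec(\delta),\qquad bD=qDb+O_\prec(\delta). \tag{3.4}
$$

In particular (3.1) gives $C\ge-O_\prec(\delta)$. The content of (3.2) is that the error is smaller than the relaxation rate $\kappa$.

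**Theorem 4.** *Assume Conditions 1 and 2, and fix $\alpha,r>0$. For large $N$, with probability at least $1-\exp(-N^r)$, the bound (2.1) holds for the given $O$ and all $T,E,\psi,\phi$ as in Theorem 1.*

### 3.3 Proof of Theorem 4

**Reductions.** Put $R=5\rho$. By Lemma 3, $\|H(g)\|\le R$ with the required probability. We may assume $\Delta_T\le1$ and $v(E)^2\ge\Delta_T$, since otherwise (2.1) is trivial.

Shells are invariant under time evolution, so the case $T>N$ follows by covering $[0,T]$ with intervals of length $N$. After rounding, it suffices to treat integers $T\le N$, energies $E\in N^{-1}\mathbb Z$ and states $\psi\in\mathcal H_{E,2\Delta}$, where $\Delta=\Delta_T\le1$. Write $v=v(E)$.

Let $U(t)$ be the Taylor polynomial of $e^{-iHt}$ of degree $N^2$, and put

$$
W(x)=\Big(1-\frac{(x-E)^2}{4R^2}\Big)^{\lceil\Delta^{-2}\rceil}.
$$

On $[-R,R]$ we have $0\le W\le1$ and $|x-E|\,W(x)\lesssim\Delta$. Also $W(x)\ge\frac12$ for $|x-E|\le2\Delta$.

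For unit $\xi,\xi'\in\mathcal F_L$ and $0\le t\le T$, set

$$
\Psi(t)=U(t)W(H)\xi,\qquad \Psi'(t)=U(t)\xi'.
$$

In these formulas $H$ may be replaced by its compression to a larger space $\mathcal F_{L'}$, which has norm at most $R$. Up to errors $O(e^{-N})$, which we omit, both vectors have norm at most one and solve the Schrödinger equation. Moreover $\|(H-E)\Psi(t)\|\lesssim\Delta$.

**Step 1: a Langevin equation.** We have $[H,O]=2(b_-^\dagger O-Ob_-)$. Inserting $b_-=\kappa b+\tilde b$ and $b=(H-iA)/2$ gives the exact identity

$$
(1-\kappa)\,i[H,O]=-\kappa\{A,O\}+2i\big(\tilde b^\dagger O-O\tilde b\big).
$$

By (3.3), $\|b_-\|\prec\delta^{1/2}$, and so $\|[A,O]\|\prec\delta^{1/2}$. Put $\kappa'=\kappa/(1-\kappa)$. For vectors $\zeta,\zeta'$ of bounded norm we obtain

$$
\langle\zeta',i[H,O]\zeta\rangle=-2\kappa'\langle\zeta',OA\zeta\rangle+O_\prec\big(\delta^{1/2}(\|D\zeta\|+\|D\zeta'\|+\delta)\big). \tag{3.5}
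$$

**Step 2: the noise is small at most times.** By (3.2) there is $0\le\eta\prec\delta^{3/2}$ such that $C_+=C+\eta\ge0$. Define

$$
e(t)^2=\langle\Psi,C_+\Psi\rangle+\langle\Psi',C_+\Psi'\rangle+\delta^{3/2}.
$$

Since $i[H,A]=2C$ and $A$ is bounded,

$$
\frac1T\int_0^Te(t)^2\,dt\prec\frac1T+\delta^{3/2}\asymp\delta\Delta^2. \tag{3.6}
$$

The operator $C_+$ is bounded and nonnegative, so $C_+^2\lesssim C_+$. With (3.4) this gives

$$
\|D\Psi\|+\|D\Psi'\|+\|DA\Psi\|\prec e. \tag{3.7}
$$

For the last term we used the third relation in (3.4) and its adjoint.

**Step 3: closed equations.** Let $u=\langle\Psi',O\Psi\rangle$ and $w=\langle\Psi',OA\Psi\rangle$. By (3.5) and (3.7),

$$
\dot u=-2\kappa'w+O_\prec(\delta^{1/2}e),
$$

$$
\dot w=-2\kappa'\langle\Psi',OA^2\Psi\rangle+2\langle O\Psi',C\Psi\rangle+O_\prec(\delta^{1/2}e).
$$

The identity $A^2+H^2=2(bb^\dagger+b^\dagger b)$ and (3.4) give $A^2\Psi=v^2\Psi+O_\prec(\Delta+e)$.

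To bound the term containing $C$, note that $bO=O\big((1-2\kappa)b-2\tilde b\big)$. Hence

$$
\|bO\Psi'\|^2=\|b\Psi'\|^2+O_\prec(\delta+\delta^{1/2}e).
$$

By (3.4) this implies $\langle O\Psi',C_+O\Psi'\rangle\prec\delta+e^2$. The Cauchy–Schwarz inequality for the form $C_+$ then gives $|\langle O\Psi',C\Psi\rangle|\prec\delta^{1/2}e+e^2$.

The combinations $y_\pm=vu\pm w$ therefore satisfy

$$
\dot y_\pm=\mp2\kappa'v\,y_\pm+O_\prec\big(\delta^{1/2}e+e^2+\delta\Delta\big). \tag{3.8}
$$

By (3.6) the time average of the error is $\prec\delta\Delta$. Equation (3.8) implies

$$
2\kappa'v\,|y_\pm|\le\mp\frac d{dt}|y_\pm|+|\text{error}|.
$$

Integrate over $[0,T]$, and use that $y_\pm$ are bounded and $1/T\lesssim\delta\Delta$. Since $u=(y_++y_-)/2v$, we find

$$
\frac1T\int_0^T|u(t)|\,dt\prec\frac\Delta{v^2}. \tag{3.9}
$$

**Step 4: a single Hamiltonian.** Divide $[0,T]$ into $N^2$ equal intervals. Let $z(t)$ be constant on each of them, with values in $\{\pm1,\pm i\}$, and set

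$$
F_z=\frac1T\int_0^Tz(t)\,U(t)^\dagger OU(t)\,dt\ W(H).
$$

This is a polynomial in $g$ of degree at most $3N^2$. By (3.9) its matrix elements between unit vectors of $\mathcal F_L$ are $\prec\Delta/v^2$. Apply Lemma 3 with $m=\lceil N^{r+3}\rceil$. Take a union bound over the $4^{N^2}$ functions $z$ and the polynomially many pairs $(T,E)$. With the required probability, all of them satisfy $\|F_z(g)\|\le N^{\alpha/2}\Delta/v^2$.

Fix such a $g$. Any unit $\psi\in\mathcal H_{E,2\Delta}$ equals $W(H)\tilde\psi$ with $\|\tilde\psi\|\le2$. The function $\langle\phi|O(t)|\psi\rangle$ has Lipschitz constant at most $2R$, so a suitable $z$ follows its phase to within $\pi/4$ at the start of each interval. The left side of (2.1) is then at most $2\sqrt2\,\|F_z(g)\|+O(1/N)$. ∎

## 4 Example: The Double-Scaled SYK Model

We now verify both conditions for the model of Section 2. The observable is the Hermitian string $O$ on the sites $K=\{1,\dots,k\}$. It anticommutes with $\Gamma_I$ exactly when $|I\cap K|$ is odd, so $\kappa=k\delta(1+o(1))$.

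### 4.1 Levels and the sign matrix

Give $\mathcal I$ the uniform probability measure, and let $x_i(I)=\mathbf 1_{i\in I}$. We use the following standard facts [20].

- There is an orthogonal decomposition $L^2(\mathcal I)=\bigoplus_{l=0}^pV_l$, in which $V_0\oplus\dots\oplus V_l$ is the space of polynomials of degree at most $l$ in the $x_i$. The $V_l$ are inequivalent irreducible representations of the symmetric group, and $\dim V_l\le N^l$.
- The space $V_l$ consists of the functions $\sum_{|U|=l}c_U\prod_{i\in U}x_i$ such that $\sum_{i\notin U'}c_{U'\cup\{i\}}=0$ whenever $|U'|=l-1$.
- Such a function has squared norm $\gamma_l\sum_U|c_U|^2$, where $\gamma_l=\binom{N-2l}{p-l}\big/\binom Np$.

We have $\gamma_l\le\delta^l$, and $\gamma_l\asymp\delta^l$ for fixed $l$. We call $l$ the level and write $P_l$ for the projection onto $V_l$.

Define $(Sf)(J)=\mathbb E_I\,\sigma_{IJ}f(I)$. Let $\sigma$ denote multiplication by $\sigma_{IJ}$ on $L^2(\mathcal I)\otimes L^2(\mathcal I)$.

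**Lemma 5.** *The following hold for large $N$. In (b)–(d) all levels are fixed.*

(a) *$S=\sum_ls_lP_l$, with $s_0=q$ and $|s_l|\le(2\delta)^l$.*

(b) *$\|(P_j\otimes P_{l'})\,\sigma\,(P_l\otimes P_{j'})\|\lesssim\delta^{|l+l'-j-j'|/2}$.*

(c) *For $l_0\ge j$, $\ \|(P_j\otimes1)\,\sigma\,(P_{>l_0}\otimes P_{j'})\|\le N^{j+j'}(2\delta)^{l_0-j}$.*

(d) *$\|(P_j\otimes P_j)\,\sigma\,(P_j\otimes P_j)\|\le1-c_j$, where $c_j>0$ does not depend on $N$.*

The proof is in Appendix A.

For real $f$ put $b(f)=M^{-1/2}\sum_If(I)b_I$, so that $b=b(1)$. Define $\mathbf b:\mathcal F_L\to L^2(\mathcal I)\otimes\mathcal F_{L-1}$ by $(\mathbf b\xi)(I)=\sqrt M\,b_I\xi$. For an operator $X$ on $L^2(\mathcal I)$ let $\mathcal N(X)=\mathbf b^\dagger X\mathbf b$.

The operators $N_l=\mathcal N(P_l)$ count the chords at level $l$. They add up to $\hat n$, so their norms $n_l$ on $\mathcal F_L$ are at most $L$.

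The exact relation $b_Ib_J^\dagger=\delta_{IJ}+\sigma_{IJ}b_J^\dagger b_I$ has two useful forms. The first is

$$
b(f)\,b(h)^\dagger=\langle f,h\rangle+\mathcal N(hSf), \tag{4.1}
$$

where $f$ and $h$ act by multiplication.

For the second, take $\xi\in V_{j'}\otimes\mathcal F_L$ and $\zeta\in V_j\otimes\mathcal F_L$. Put $F(I,J)=\sqrt M\,b_I\xi(J)$ and $G(I,J)=\sqrt M\,b_J\zeta(I)$. Then

$$
\langle\mathbf b^\dagger\zeta,\mathbf b^\dagger\xi\rangle=\langle\zeta,\xi\rangle+\sum_{l,l'}\langle G_{l'},\sigma F_l\rangle,\qquad F_l=(P_l\otimes1)F,\quad G_{l'}=(1\otimes P_{l'})G. \tag{4.2}
$$

Here $\|F_l\|^2\le n_l\|\xi\|^2$ and $\|G_{l'}\|^2\le n_{l'}\|\zeta\|^2$, and the $(l,l')$ term involves exactly the block in Lemma 5(b).

We also have $\|F\|^2\le L\|\xi\|^2$ and $\|G\|^2\le L\|\zeta\|^2$. Lemma 5(c), and its version with $I$ and $J$ exchanged, therefore allow us to restrict the sum to $l,l'\le l_0$. The error is at most $N^{-1}\|\xi\|\|\zeta\|$, with $l_0$ depending only on $j$, $j'$ and $a$.

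### 4.2 Occupation of the low levels

**Lemma 6.** *For every fixed $l$, $\ n_l\prec1$.*

*Proof.* Fix $a$ and $0<\epsilon<\frac12$, and put $\omega_l=(1+l)^{\epsilon\log N}$. Let $j$ maximize $n_l/\omega_l$ over $0\le l\le p$. It suffices to show $n_j/\omega_j\lesssim1$, because then $n_l\lesssim N^{\epsilon\log(1+l)}$ for all $l$, and $\epsilon$ is arbitrary.

If $\epsilon\log(1+j)\ge a$, then $\omega_j\ge L\ge n_j$ and we are done. Otherwise $j$ is bounded by a constant.

The number $n_j$ is the supremum of $\|\mathbf b^\dagger\xi\|^2$ over unit $\xi\in V_j\otimes\mathcal F_{L-1}$. Apply (4.2) with $\zeta=\xi$. By the choice of $j$,

$$
\sqrt{n_ln_{l'}}\le n_j\left(\frac{\sqrt{(1+l)(1+l')}}{1+j}\right)^{\epsilon\log N}.
$$

There are three kinds of terms with $l,l'\le l_0$.

- If $l=l'=j$, the term is at most $(1-c_j)n_j$ by Lemma 5(d).
- If $l+l'\le2j$ and $(l,l')\ne(j,j)$, the fraction in parentheses is strictly below one. The term is $o(1)\,n_j$.
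- If $l+l'=2j+m$ with $m\ge1$, the fraction is at most $e^{m/2}$. By Lemma 5(b) the term is $\lesssim N^{\epsilon m/2}N^{-m/4}n_j=o(1)\,n_j$.

Thus $n_j\le2+(1-c_j+o(1))\,n_j$, which gives $n_j\lesssim1$. ∎

Consequently $\|\mathcal N(X)\|\prec\|X\|$ whenever the ranges of $X$ and $X^\dagger$ lie in bounded levels. For arbitrary $X$ we still have $\|\mathcal N(X)\|\le L\|X\|$. This cruder bound handles the part of $S$ above a large fixed level, by Lemma 5(a).

### 4.3 Commutation relations at finite $N$

Let $y_1,\dots,y_{N-1}$ be a real orthonormal basis of $V_1$. Put

$$
\beta_\mu=b(y_\mu),\qquad \beta=P_1\mathbf b=\sum_\mu y_\mu\otimes\beta_\mu,\qquad \bar\beta=\sum_\mu y_\mu\otimes\beta_\mu^\dagger .
$$

Then $N_1=\beta^\dagger\beta$. Lemma 6 gives $\|\bar\beta\|\prec\sqrt N$, and so $\|s_1\bar\beta\|\prec1$.

For a pair of sites $U$, let $\Pi_U$ project onto the mean-zero functions of $x_U=(x_i)_{i\in U}$. This space has dimension three. Put $\beta_U=\Pi_U\mathbf b$.

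**Lemma 7.** *We have*

$$
bb^\dagger=1+q\,b^\dagger b+s_1N_1+O_\prec(\delta^2), \tag{4.3}
$$

$$
\beta b^\dagger=q\,b^\dagger\beta+s_1\bar\beta b+O_\prec(\delta^{1/2}), \tag{4.4}
$$

$$
\frac1{N-1}\sum_\mu\beta_\mu\beta_\mu^\dagger=1+O_\prec(\delta), \tag{4.5}
$$

$$
\|(\beta_Ub^\dagger-q\,b^\dagger\beta_U)\xi\|\prec\delta^{1/2}\|\beta_U\xi\|+\delta\|\xi\|. \tag{4.6}
$$

*Proof.* Equation (4.3) is (4.1) with $f=h=1$, combined with Lemmas 5(a) and 6.

For (4.4), use (4.2) with $j=1$ and $j'=0$. The terms $(l,l')=(1,0)$ and $(0,1)$ give exactly $q\,b^\dagger\beta$ and $s_1\bar\beta b$. Every other term has $l+l'\ne1$, and is $\prec\delta^{1/2}$ by Lemmas 5(b) and 6.

By (4.1), the left side of (4.5) equals $1+\mathcal N(X)$, where $X=(N-1)^{-1}\sum_\mu y_\mu Sy_\mu$. The kernel of $X$ is

$$
\sigma_{IJ}\,\frac{|I\cap J|-p\delta}{p(1-\delta)} .
$$

Its mean modulus in each row is $\lesssim1/p\asymp\delta$, so $\|X\|\lesssim\delta$ by the Schur test. The operator $X$ is permutation invariant, and hence scalar on each $V_l$. Multiplication by $y_\mu$ lowers the level by at most one, and $\|y_\mu\|_\infty^2\le N$. So $\|XP_l\|\le N(2\delta)^{l-1}$ for $l\ge1$. These two bounds and Lemma 6 give (4.5).

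For (4.6), let $f$ be a real unit vector in the range of $\Pi_U$. Every value of $x_U$ has probability $\gtrsim\delta^2$, so $\|f\|_\infty\lesssim1/\delta$. Hence (4.1) gives

$$
b(f)b^\dagger=q\,b^\dagger b(f)+s_1\mathcal N(P_1f)+O_\prec(\delta). \tag{4.7}
$$

A unit vector $y\in V_1$ has the form $\sum_i c_ix_i$, with $\sum_i c_i=0$ and $\sum_i|c_i|^2\asymp1/\delta$. Its conditional expectation given $x_U$ is

$$
y^0=\sum_{i\in U}c_i(x_i-\delta'),\qquad \delta'=\frac{p-|I\cap U|}{N-2},
$$

so $\|y^0\|_\infty\lesssim\delta^{-1/2}$. Its conditional variance is $\lesssim\delta\sum_i|c_i|^2\lesssim1$.

It follows that $\|f(y-y^0)\|\lesssim1$. The remaining piece $fy^0$ is a function of $x_U$, of norm $\lesssim\delta^{-1/2}$, whose mean has modulus at most one. Therefore

$$
\|P_1f\,\Pi_U\|\lesssim\delta^{-1/2},\qquad \|P_1f(1-\Pi_U)\|\lesssim1 .
$$

This gives $\|\mathcal N(P_1f)\xi\|\prec\delta^{-1/2}\|\beta_U\xi\|+\|\xi\|$. Insert this bound in (4.7) and let $f$ run over a basis. ∎

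Equation (4.3) proves (3.1), so (3.4) is now available.

For the rest of this section put $c=b/\rho$, so that $\|c\|\le1+O_\prec(\delta)$. Choose $n\asymp\log N$ with $q^n\le\delta$. Products of $O(n)$ factors $c$ and $c^\dagger$ then have bounded norm.

For a unit vector $\xi$ let $\xi_m=c^m\xi$. The definition of $D$ and iteration of the last relation in (3.4) give, for $m\le2n+2$,

$$
\xi_m=c^\dagger\xi_{m+1}+\rho^{-2}D\xi_m,\qquad q^m\|D\xi_m\|\prec\|D\xi\|+\delta. \tag{4.8}
$$

### 4.4 The weak noise condition

**Proposition 8.** *Condition 2 holds.*

*Proof.* Put $h_m=q^m\|\beta_U\xi_m\|$. Apply $\beta_U$ to the first relation in (4.8) and use (4.6). This yields

$$
h_m\le\big(1+O_\prec(\delta^{1/2})\big)h_{m+1}+O_\prec(\|D\xi\|+\delta).
$$

Since $h_n\prec\delta$, we obtain $\|\beta_U\xi\|\prec\|D\xi\|+\delta$.

The indicator function of the terms that anticommute with $O$ is

$$
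\sum_{\emptyset\ne K'\subset K}(-2)^{|K'|-1}\prod_{i\in K'}x_i .
$$

The operator $\tilde b$ is $b(\cdot)$ applied to this function minus its mean. After centering, each term with $|K'|\le2$ has norm at most $\delta^{1/2}$ and lies in the range of some $\Pi_U$. It contributes $\prec\delta^{1/2}(\|D\xi\|+\delta)$. Each term with $|K'|\ge3$ has norm at most $\delta^{3/2}$ and degree at most $k$. It contributes $\prec\delta^{3/2}$ by Lemma 6. ∎

### 4.5 The positive commutator

The obstacle to (3.2) is the term $s_1N_1$ in (4.3), which has size $\delta$. We show that on vectors where $D$ is small, its expectation value is almost independent of the vector.

**Proposition 9.** *There is a number $0\le\nu\lesssim1$ such that, for all unit $\xi\in\mathcal F_L$,*

$$
|\langle\xi,N_1\xi\rangle-\nu|\prec\|D\xi\|+\delta^{1/2}.
$$

*Proof.* Write $\varepsilon=\|D\xi\|+\delta^{1/2}$. By (4.4) and (4.8),

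$$
\beta\xi_m=q\,c^\dagger\beta\xi_{m+1}+s_1\bar\beta\xi_{m+2}+O_\prec(q^{-m}\varepsilon).
$$

Iterating $n$ times gives

$$
\beta\xi=s_1\sum_{m<n}q^m\,c^{\dagger m}\bar\beta\,\xi_{m+2}+O_\prec(\varepsilon).
$$

Define $\Lambda(X)=(N-1)^{-1}\sum_\mu\beta_\mu X\beta_\mu^\dagger$. Taking the squared norm, we find

$$
\langle\xi,N_1\xi\rangle=s_1^2(N-1)\sum_{m,m'<n}q^{m+m'}\big\langle\xi_{m'+2},\Lambda(c^{m'}c^{\dagger m})\,\xi_{m+2}\big\rangle+O_\prec(\varepsilon). \tag{4.9}
$$

The prefactor $s_1^2(N-1)$ is bounded.

We evaluate (4.9) by normal ordering. For $1\le m\le n$, equation (3.1) and induction give

$$
c\,c^{\dagger m}=q^mc^{\dagger m}c+(1-q^m)\,c^{\dagger(m-1)}+O_\prec(\delta).
$$

The two coefficients are nonnegative and add up to one. Repeated use of this relation gives

$$
c^{m'}c^{\dagger m}=\sum_{j=0}^{\min(m,m')}t_j\,c^{\dagger(m-j)}c^{m'-j}+O_\prec(\delta),
$$

where the $t_j=t_j(m,m',q)$ form a probability vector.

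A single component of (4.4) reads $\beta_\mu c^\dagger=q\,c^\dagger\beta_\mu+O_\prec(\delta^{1/2})$, because $\|s_1\beta_\mu^\dagger\|\prec\delta$. This relation, its adjoint and (4.5) give

$$
\Lambda\big(c^{\dagger(m-j)}c^{m'-j}\big)=q^{m+m'-2j}\,c^{\dagger(m-j)}c^{m'-j}+O_\prec(\delta^{1/2}).
$$

The remaining matrix element is

$$
\langle\xi_{m'+2},c^{\dagger(m-j)}c^{m'-j}\xi_{m+2}\rangle=\|\xi_s\|^2,\qquad s=m+m'+2-j .
$$

Now $\|\xi_{i+1}\|^2=\|\xi_i\|^2-\rho^{-2}\langle\xi_i,D\xi_i\rangle$, so (4.8) implies $\|\xi_s\|^2=1+O_\prec(q^{-s}\varepsilon)$. The factor $q^{-s}$ is compensated by $q^{m+m'}$ in (4.9), and there are only $O(\log^2N)$ pairs $(m,m')$. The claim follows with

$$
\nu=s_1^2(N-1)\sum_{m,m'<n}\ \sum_jt_j\,q^{2(m+m'-j)},
$$

which is bounded and does not depend on $\xi$. ∎

**Proposition 10.** *The inequality (3.2) holds.*

*Proof.* Put $\rho_*^2=(1+s_1\nu)/(1-q)=\rho^2+O(\delta)$. Let $d=\max(\|b\|^2-\rho_*^2,\,0)$, so that $d\prec\delta$. The operator

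$$
B=\rho_*^2+d-b^\dagger b
$$

is bounded and nonnegative on $\mathcal F_L$, and $D=B+O_\prec(\delta)$. Hence $\|D\xi\|\prec\langle\xi,B\xi\rangle^{1/2}+\delta$ for unit $\xi$.

Rewrite (4.3) as

$$
bb^\dagger=\rho_*^2+qd-qB+\mathcal E,\qquad \mathcal E=s_1(N_1-\nu)+O_\prec(\delta^2). \tag{4.10}
$$

Proposition 9 gives $|\langle\xi,\mathcal E\xi\rangle|\prec\delta\langle\xi,B\xi\rangle^{1/2}+\delta^{3/2}$. By the inequality of arithmetic and geometric means,

$$
\pm\mathcal E\le\min(q,1-q)\,B+O_\prec(\delta^{3/2}).
$$

We use this twice. First, (4.10) gives $\|b\|^2\le\rho_*^2+qd+O_\prec(\delta^{3/2})$, and therefore $d\prec\delta^{3/2}$. Second,

$$
C=(1-q)(B-d)+\mathcal E\ge-O_\prec(\delta^{3/2}).\qquad∎
$$

### 4.6 Proof of Theorem 1

Conditions 1 and 2 hold, so Theorem 4 applies to the string on $K$. The law of $H$ is invariant under the action of $SO(N)$ on the Majorana operators. Hence the same probability bound holds for each fixed element of $\mathcal A_k$.

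Since $\|\chi(e)-\chi(e')\|=|e-e'|$, the set $\mathcal A_k$ has a $1/N$-net in operator norm with $e^{O(N\log N)}$ elements. Apply Theorem 4 to every element of the net, with $\alpha/2$ in place of $\alpha$ and $r+2$ in place of $r$. A union bound completes the proof. ∎

## 5 Relation to the Standard Form of the ETH Ansatz

### 5.1 Matrix elements

Srednicki's ansatz [2] writes a matrix element as a smooth diagonal function plus a fluctuation of size $e^{-S/2}$, where $S$ here denotes the entropy. Corollary 2 shows that for $O\in\mathcal A_k$ the diagonal function vanishes at large $N$, and that no bulk eigenstate is exceptional. The exceptional fractions studied in [3, 4] are exactly zero. Our threshold, however, is $S^{-1/8+\alpha}$ with $S\asymp N$, whereas [4] aims at an exponentially small one. We do not prove the exponential size of the fluctuations.

The uniformity over $\mathcal A_k$ has a direct meaning. For $k=2$ it says that the Majorana covariance matrix of every bulk eigenstate has operator norm at most $N^{-1/8+\alpha}v^{-2}$. All natural occupation numbers therefore tend to $1/2$. In the quadratic model the same norm equals one for every eigenstate. More generally, the reduced state of every bulk eigenstate on any fixed number of modes is asymptotically maximally mixed, even if the modes are chosen after the eigenstate is known.

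### 5.2 The relaxation time

Corollary 2 gives thermalization for $T\ge N^{1/2+\epsilon}$. We now show that the exponent $1/2$ cannot be lowered.

Let $\operatorname{tr}$ be the normalized trace, and regard $X(t)=e^{-iHt}$ as a unit vector in the matrix-valued version of $\mathcal F$. Conjugation by $O$ reverses the sign of those $g_I$ whose terms anticommute with $O$. Let $\hat n_-$ be the number operator of these couplings. Then

$$
\mathbb E\operatorname{tr}\big(O(t)O\big)=\big\langle X,(-1)^{\hat n_-}X\big\rangle\ge1-2\langle X,\hat n_-X\rangle=1-2\kappa\langle X,\hat nX\rangle ,
$$

where the last step uses permutation symmetry.

For $t\le N$ we may replace $X(t)$ by its Taylor polynomial $U(t)$ throughout, with negligible error. Then $i[H,\hat n]=A$ gives $\langle X,\hat nX\rangle\lesssim t$. Consequently

$$
\mathbb E\operatorname{tr}\big(O(t)O\big)\ge1-O(t/\sqrt N)-o(1).
$$

The initial state proportional to $1+O$ thus keeps a polarization of order one for a time of order $\sqrt N$. The limiting spectral law is a density on $[-E_0,E_0]$ [21], so this remains true after projecting the state onto $\{v\ge v_0\}$ for small $v_0$.

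The damping rate in (3.8) is $2\kappa v(E)$ to leading order. For $k=1$, $E=0$ and small $\lambda$ it becomes $2\sqrt\lambda/p$. This agrees with the decay rate of the large-$p$ correlator $(\cosh\sqrt\lambda\,t)^{-2/p}$ of [22].

## 6 Summary and Discussion

We gave two operator inequalities that imply the strong ETH and thermalization in finite time, and we proved both for the double-scaled SYK model. The positive commutator plays the role of the mixing condition of [4], since it prevents the noise from being large for more than a small fraction of the time. The occupation bound plays the role of clustering, since it controls moments of every polynomial order at once.

Three questions remain open in this approach.

1. **Precision.** The exponent $1/8$ comes from the error $\delta^{3/2}$ in (3.2), and we do not expect it to be sharp. Exponential precision is beyond the method.
2. **Spectral edges.** The bound is informative only when $E_0-|E|\gg N^{-1/8+\alpha}$. It does not cover the ground state.
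3. **Fixed interaction order.** For fixed $p$ the chord operators do not form an approximate $q$-oscillator with $q$ bounded away from one. The corresponding statement for the quartic model needs a different argument.

## Appendix A. Proof of the Inequalities in Lemma 5

### A.1 Part (a)

The operator $S$ is permutation invariant, so it is scalar on each $V_l$. Test it on $f=\prod_{i=1}^l(x_{2i-1}-x_{2i})\in V_l$, at a set $J$ that contains $2i-1$ and not $2i$ for every $i\le l$. Then $f(J)=1$.

In $\sum_I\sigma_{IJ}f(I)$ each of the $l$ pairs contributes a factor $-2$. What remains is a sum of $\binom{N-2l}{p-l}$ signs. Hence $|s_l|\le2^l\gamma_l\le(2\delta)^l$. ∎

### A.2 Part (b)

Let $F\in V_l\otimes V_{j'}$ and $G\in V_j\otimes V_{l'}$. Write

$$
F=\sum c(\mathbf i,\mathbf j)\,x_{\mathbf i}(I)\,x_{\mathbf j}(J),\qquad G=\sum c'(\mathbf i',\mathbf j')\,x_{\mathbf i'}(I)\,x_{\mathbf j'}(J).
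$$

The sums run over ordered tuples of lengths $l,j'$ and $j,l'$ respectively, and $x_{\mathbf i}$ is the corresponding monomial. By Section 4.1 we may choose the tensors $c,c'$ with three properties:

- They vanish when a tuple has a repeated entry.
- Their sum over any single entry is zero.
- $\|F\|^2\asymp\delta^{l+j'}\|c\|^2$ and $\|G\|^2\asymp\delta^{j+l'}\|c'\|^2$.

The expectation of $\sigma_{IJ}$ times the four monomials depends only on the partition $\tau$ of the index positions according to equality of entries. Call it $w(\tau)$. Let $m(\tau)$ be the number of blocks meeting $\mathbf i$ or $\mathbf i'$, plus the number of blocks meeting $\mathbf j$ or $\mathbf j'$. Then $|w(\tau)|\le\delta^{m(\tau)}$.

Möbius inversion gives $w(\tau)=\sum_{\pi\le\tau}\tilde w(\pi)$, the sum being over refinements of $\tau$. Refining a partition cannot decrease $m$, so $|\tilde w(\pi)|\lesssim\delta^{m(\pi)}$. Thus

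$$
\langle G,\sigma F\rangle=\sum_\pi\tilde w(\pi)\,\Sigma_\pi ,
$$

where $\Sigma_\pi$ is the sum of $\bar c'c$ over all entries that are constant on the blocks of $\pi$.

The sum $\Sigma_\pi$ vanishes if $\pi$ has a singleton, or a block with two positions from the same tuple. Otherwise the Cauchy–Schwarz inequality bounds it by $\|c\|\|c'\|$ times a factor $\sqrt N$ for each block contained in one tensor.

Converting $\|c\|\|c'\|$ into $\|F\|\|G\|$ costs $\delta^{-1/2}$ per position. Assign charge $+1$ to positions in $\mathbf i,\mathbf j'$ and charge $-1$ to positions in $\mathbf j,\mathbf i'$. The total contribution of each block is then as follows.

| Tuples met by the block | Factor | Charge |
|---|---|---|
| $\mathbf i,\mathbf i'$ or $\mathbf j,\mathbf j'$ | $1$ | $0$ |
| $\mathbf i,\mathbf j$ or $\mathbf i',\mathbf j'$ | $\delta\sqrt N\asymp1$ | $0$ |
| $\mathbf i,\mathbf j'$ or $\mathbf j,\mathbf i'$ | $\delta$ | $\pm2$ |
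| three tuples | $\delta^{1/2}$ | $\pm1$ |
| all four tuples | $1$ | $0$ |

Every block contributes $\lesssim\delta^{|\text{charge}|/2}$. The total charge is $l+l'-j-j'$, and the number of partitions is bounded. ∎

### A.3 Part (c)

Take real orthonormal bases $(y_\mu)$ of $V_j$ and $(y'_\nu)$ of $V_{j'}$. The function $\sum_\mu y_\mu^2$ is constant by permutation invariance, so $\|y_\mu\|_\infty^2\le N^j$. Likewise $\|y'_\nu\|_\infty^2\le N^{j'}$.

Write $G=\sum_\mu y_\mu(I)G_\mu(J)$ and $F=\sum_\nu F_\nu(I)y'_\nu(J)$, where each $F_\nu$ has levels above $l_0$. Then

$$
\langle G,\sigma F\rangle=\sum_{\mu,\nu}\big\langle y'_\nu G_\mu,\ S(y_\mu F_\nu)\big\rangle .
$$

The function $y_\mu F_\nu$ has levels above $l_0-j$. Part (a) and the Cauchy–Schwarz inequality in $\mu,\nu$ give the bound. ∎

### A.4 Part (d)

The operator is self-adjoint, so it suffices to bound $\big|\mathbb E\,\sigma_{IJ}|F|^2\big|$ for unit $F\in V_j\otimes V_j$.

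As in [11], generate $I$ by sampling $p$ disjoint pairs of sites uniformly and choosing one site from each pair with a fair coin. Call a pair *mixed* if exactly one of its sites lies in $J$, and let $m$ be the number of mixed pairs.

Given $J$ and the pairs, $|F|^2$ is a polynomial of degree at most $2j$ in the coins. Up to a fixed sign, $\sigma_{IJ}$ is the parity of the $m$ coins of the mixed pairs. The average of $\sigma_{IJ}|F|^2$ over the coins therefore vanishes when $m>2j$. It follows that

$$
\big|\mathbb E\,\sigma_{IJ}|F|^2\big|\le1-\mathbb E\big[\,|F|^2\,\mathbb P(m>2j\mid I,J)\,\big].
$$

Given $I$ and $J$, the partners of the sites of $I$ form a uniform injection into the complement of $I$. The number $m$ is at least the number of sites in $I\setminus J$ whose partner lies in $J\setminus I$.

If $|I\cap J|\le p/2$, this number dominates a hypergeometric variable with $p/2$ draws and $p/2$ marked sites among $N-p$. That variable is asymptotically Poisson with mean $\lambda/8$. Hence $\mathbb P(m>2j\mid I,J)\ge2c_j$ for some constant $c_j>0$.

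The event $|I\cap J|>p/2$ has probability at most $(4\delta)^{p/2}$, and $\|F\|_\infty^2\le N^{2j}$. It therefore carries only $o(1)$ of the weight of $|F|^2$. The right side above is at most $1-c_j$ for large $N$. ∎

## References

[1] J. M. Deutsch, *Quantum statistical mechanics in a closed system*, Phys. Rev. A 43 (1991) 2046.

[2] M. Srednicki, *The approach to thermal equilibrium in quantized chaotic systems*, J. Phys. A 32 (1999) 1163.

[3] T. Yoshizawa, E. Iyoda and T. Sagawa, *Numerical large deviation analysis of the eigenstate thermalization hypothesis*, Phys. Rev. Lett. 120 (2018) 200604.

[4] T. Kawamoto, *A strategy for proving the strong eigenstate thermalization hypothesis: chaotic systems and holography*, arXiv:2411.09746.

[5] G. Cipolloni, L. Erdős and D. Schröder, *Eigenstate thermalization hypothesis for Wigner matrices*, Commun. Math. Phys. 388 (2021) 1005.

[6] H. Tasaki, *Macroscopic irreversibility in quantum systems: ETH and equilibration in a free fermion chain*, arXiv:2401.15263.

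[7] N. Tsuji, *Strong eigenstate thermalization in Singer-cycle Clifford circuits*, arXiv:2611.22391.

[8] J. Sonner and M. Vielma, *Eigenstate thermalization in the Sachdev-Ye-Kitaev model*, JHEP 11 (2017) 149.

[9] A. K. Saha, *Full eigenstate thermalization in all-to-all Majorana models*, arXiv:2611.40470.

[10] A. Basu, P. K. Kothari and S. Midha, *Sharp bounds on ground state energy of the SYK model*, arXiv:2607.27185.

[11] Y. He, *Free energy and spectral edge of the SYK model*, arXiv:2607.18998.

[12] L. Benigni and G. Cipolloni, *Local law and delocalization for the Sachdev-Ye-Kitaev model*, arXiv:2608.03771.

[13] Y. He, *On eigenvectors of the SYK model*, arXiv:2609.35024.

[14] M. Nanda and D. Wang, *An uncertainty principle for entanglement*, arXiv:2609.39126.

[15] M. Berkooz, M. Isachenkov, V. Narovlansky and G. Torrents, *Towards a full solution of the large N double-scaled SYK model*, JHEP 03 (2019) 079.

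[16] H. W. Lin, *The bulk Hilbert space of double scaled SYK*, JHEP 11 (2022) 060.

[17] A. S. Bandeira, D. Kunisky, P. Nizić-Nikolac, L. Pesenti and R. Wang, *Matrix concentration and equivalent operators on Fock spaces*, arXiv:2610.01982.

[18] C. R. Putnam, *Commutation Properties of Hilbert Space Operators and Related Topics*, Springer, 1967; T. Kato, *Smooth operators and commutators*, Studia Math. 31 (1968) 535.

[19] M. Bożejko and R. Speicher, *An example of a generalized Brownian motion*, Commun. Math. Phys. 137 (1991) 519.

[20] Y. Filmus, *An orthogonal basis for functions over a slice of the Boolean hypercube*, Electron. J. Combin. 23 (2016) P1.23.

[21] R. Feng, G. Tian and D. Wei, *Spectrum of SYK model*, Peking Math. J. 2 (2019) 41.

[22] J. Maldacena and D. Stanford, *Remarks on the Sachdev-Ye-Kitaev model*, Phys. Rev. D 94 (2016) 106002.
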